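# One-sided costs and the space in Cutting Planes with small coefficients

Claude

*Autonomous unpublished manuscript*

## Abstract

Every unsatisfiable CNF formula has a Cutting Planes refutation that keeps only five inequalities in memory, but the known construction needs exponentially large coefficients. Galesi, Pudlák and Thapen asked whether constant space is still enough when the coefficients are polynomially bounded.

We prove that it is not. We give explicit 4-CNF formulas of size $N$ for which every refutation with space $s$ and coefficients bounded by $W$ satisfies $s\log(2NW+1)\ge N^{\Omega(1)}$. The bound holds for refutations of any length, and even with semantic inferences. In particular, Cutting Planes with polynomial coefficients requires space $N^{\Omega(1)}$.

The accounting in the proof resembles the blue pebbling cost of Jaser and Torán. We color an assignment blue or red according to whether it satisfies the clauses and inequalities in memory, and we charge a refutation only for the blue assignments it loses.

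## 1 Introduction

The space of a refutation is the number of lines that must be kept in memory while it is verified. For Resolution this measure is well understood, largely through games. Much less is known for Cutting Planes, the system that refutes a formula by reasoning with integer linear inequalities. A refutation may run for exponentially many steps and make almost no progress in each. A space lower bound therefore needs a way of measuring progress that does not depend on length.

Jaser and Torán [JT26] recently found such a measure for the red–blue pebble game. In their *blue cost*, only the answers of one color are paid for, and any number of answers of the other color is free. They showed that this one-sided price characterizes space in tree-like Resolution.

Our accounting is similar, with the assignments of a formula in place of the vertices of a graph. An assignment is *blue* at a given time if it satisfies all the inequalities in memory, and *red* otherwise. A refutation may turn red assignments blue as often as it likes, for free. It pays only for the blue assignments that it turns red. We show that a suitable interval of small one-sided cost is quiet for *both* colors. Nesting many such intervals produces a single memory configuration that cannot be written with few small inequalities.

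### 1.1 Related results

Galesi, Pudlák and Thapen [GPT15] proved that every unsatisfiable formula has a Cutting Planes refutation in space 5. For coefficients bounded by a constant, they proved a lower bound of $\Omega((\log\log n)^{1/4})$ for the complete tree contradiction $\mathrm{CT}_n$, which consists of all $2^n$ full clauses on $n$ variables. They asked whether constant space always suffices with polynomially bounded coefficients. This restriction is known as $\mathrm{CP}^*$; see [BN21] for a survey.

Communication complexity gives trade-offs between length and space [HN12, GP18, RNV16]. It also separates Cutting Planes from $\mathrm{CP}^*$ when both resources are bounded at once [RMN+20]. These arguments give nothing for very long refutations. To our knowledge, no superconstant space lower bound was known for polynomial coefficients on any formula. None was known for formulas of bounded width either, even with constant coefficients.

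Several of our tools come from earlier work.

- Lemma 7 is a quantitative form of the density-restoring partition of [GLM+16, GPW17].
- Evaluating a Sherali–Adams pseudo-distribution on rectangles of a lifted formula goes back to [CLRS16, KMR17]. Related pseudo-measures give length lower bounds in [RPR23, REGR26].
- The observation that a refutation can only shrink its solution set slowly is the starting point of the lower bound in [GPT15].
- The pattern that we finally extract from a configuration resembles Beigel's ODD-MAX-BIT function [Bei94].

### 1.2 Our results

**Theorem 1.** *There are a constant $\gamma>0$ and an explicit infinite family of unsatisfiable 4-CNF formulas with the following property. If a formula in the family has size $N$, then every semantic Cutting Planes refutation of it with space $s$ and coefficients bounded by $W$ satisfies*
$$s\log(2NW+1)\ \ge\ N^{\gamma}.$$

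These formulas therefore need space $N^{\Omega(1)}$ in $\mathrm{CP}^*$. They also show that coefficients of magnitude $2^{N^{\Omega(1)}}$ cannot be avoided in the space 5 theorem.

**Corollary 2.** *Every semantic Cutting Planes refutation of $\mathrm{CT}_n$ with space $s$ and coefficients bounded by $W$ satisfies $s\log(2nW+1)\ge n^{\Omega(1)}$.*

| Coefficients | $\mathrm{CT}_n$ | 4-CNF of size $N$, worst case |
|---|---|---|
| unbounded | at most $5$ | at most $5$ |
| polynomial in the number of variables | $n^{\Omega(1)}$ † | $N^{\Omega(1)}$ † |
| constant | $n^{\Omega(1)}$ †, previously $\Omega((\log\log n)^{1/4})$ | $N^{\Omega(1)}$ † |

*Table 1: Space in Cutting Planes. Bounds marked † are proved here, and the others are from [GPT15].*

The formulas are lifted pigeonhole principles. Under the uniform measure, a single axiom removes an inverse polynomial fraction of the assignments, which is far too much for our purpose. In Section 3 we construct a signed measure under which an axiom removes almost nothing. In Section 4 we use it to define the blue cost of an interval and to find quiet intervals. In Section 5 we nest these intervals and show that each level doubles the number of values taken by the linear forms in memory.

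## 2 Preliminaries

Logarithms are to base 2.

### 2.1 Cutting Planes basics

A clause is identified with the inequality stating that its literals sum to at least 1.

**Definition 3 (Space in Cutting Planes).** A *semantic Cutting Planes refutation* of a CNF formula is a sequence $\mathbb M_0,\dots,\mathbb M_T$ of sets of integer linear inequalities. The first set is empty and the last has no 0/1 solution. Each step does one of the following:

- it downloads a clause of the formula;
- it erases an inequality;
- it adds an inequality satisfied by all 0/1 solutions of the current set.

The *space* is $\max_t|\mathbb M_t|$. The *coefficients are bounded by $W$* if every coefficient of a variable has absolute value at most $W$.

Ordinary Cutting Planes refutations are a special case.

### 2.2 Formulas

Throughout, $c$ is a sufficiently large power of two, and
$$h=c^{32},\qquad n=4h,\qquad k=2\log h,\qquad Q=n2^k,\qquad m=Q^{200}.$$

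Let $Z=\{0,1\}^k$, and write a value $\zeta\in Z$ as a pair $(\zeta',\zeta'')$ of strings of length $\log h$. If $\zeta''\ne0$, the value belongs to the *main hole* $\zeta'$. Otherwise it belongs to the *spare hole* $\zeta'$. Thus there are $h$ main holes with $h-1$ values each, and $h$ spare holes with one value each.

Each pigeon $i\in[n]$ has a *pointer* $x_i\in[m]$ and a *table* $y_i\in Z^m$. Its value is $z_i=y_i(x_i)$, and it *sits* in the hole of $z_i$. Let $\Omega$ be the set of all pairs $\omega=(x,y)$.

**Definition 4 (The formula $\Phi_c$).** For each pointer or table entry $u$, number its possible values $1,\dots,d$. Introduce Boolean variables $[u=a]$ for $1\le a\le d$ and $[u>a]$ for $0\le a\le d$. The *domain clauses* are
$$[u>0],\qquad \neg[u>d],\qquad \neg[u>a-1]\vee[u=a]\vee[u>a]\quad(1\le a\le d).$$
For all pigeons $i\ne j$, all $a,b\in[m]$, and all values $\zeta_1,\zeta_2$ in the same hole, there is a *collision clause*
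$$\neg[x_i=a]\vee\neg[y_i(a)=\zeta_1]\vee\neg[x_j=b]\vee\neg[y_j(b)=\zeta_2].$$

The domain clauses force each $u$ to receive at least one value. There are $4h$ pigeons and $2h$ holes, so $\Phi_c$ is unsatisfiable. Its size $N$ is polynomial in $c$. We identify each $\omega\in\Omega$ with the Boolean assignment that it defines. This assignment satisfies all domain clauses and falsifies some collision clause.

### 2.3 Sketches and colors

**Definition 5 (Run).** A *sketch* is a map
$$\varphi(x,y)=\sum_{i\in[n]}\varphi^x_i(x_i)+\sum_{i\in[n]}\varphi^y_i(y_i)$$
from $\Omega$ to an abelian group that takes at most $2^c$ values. A *run* is a sequence $\Omega=S_0,S_1,\dots,S_T=\emptyset$ of subsets of $\Omega$ such that:

1. each $S_t$ is a union of fibers of some sketch $\varphi_t$;
2. for each $t<T$, there is one collision clause falsified by all points of $S_t\setminus S_{t+1}$.

At time $t$, the points of $S_t$ are *blue* and the other points are *red*.

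Any partial sum of the terms of a sketch also takes at most $2^c$ values, as one sees by fixing the remaining arguments. For a set of pigeons, we call the two corresponding partial sums the *$x$-part* and the *$y$-part* of the sketch on that set.

**Theorem 6.** *For all sufficiently large $c$, there is no run.*

*Proof of Theorem 1 and Corollary 2 from Theorem 6.* Suppose that a refutation of $\Phi_c$ has $(2NW+1)^s\le2^c$. Let $S_t$ be the set of points of $\Omega$ satisfying $\mathbb M_t$. Every Boolean variable depends on only one pointer or one table. Hence the vector of linear forms in $\mathbb M_t$ is a sketch. Only the download of a collision clause can turn a blue point red, so $(S_t)$ is a run. This contradicts Theorem 6, and therefore $s\log(2NW+1)>c\ge N^\gamma$.

For the complete tree contradiction on $n'$ variables, take the largest $c$ for which $\Phi_c$ has at most $n'$ variables, and set the extra variables to 0. A download now turns at most one point of $\Omega$ red, and this point falsifies a collision clause. The same argument applies. ∎

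### 2.4 Two inequalities

We use two standard facts.

**Hypercontractivity** (Bonami; see [OD14, Chapter 9]). If $f$ is a multilinear polynomial of degree at most $j$ in independent uniform signs, and $p\ge2$, then $\|f\|_p\le(p-1)^{j/2}\|f\|_2$.

**Concentration** [Mar96]. Let $A,A'$ be events of positive probability in a product of $d$ finite probability spaces. Then some point of $A$ and some point of $A'$ differ in at most
$$\sqrt{\tfrac d2\ln(1/\Pr[A])}+\sqrt{\tfrac d2\ln(1/\Pr[A'])}$$
coordinates.

## 3 A measure that ignores the axioms

Put
$$\kappa=c^{10},\qquad \varepsilon=c^{-9},\qquad \tau=2^{-\kappa/8}.$$
For a set $P$ of pigeons, let $\Omega_P$ be the set of choices of their pointers and tables. We write $\mu$ for the uniform probability measure on $\Omega_P$. A *rectangle* is a set $X\times Y$, where $X$ is a set of pointer vectors and $Y$ is a set of table vectors.

### 3.1 Cells

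A *cell over $P$* is a nonempty rectangle $R=X\times Y\subseteq\Omega_P$ for which there is a set $I\subseteq P$ such that:

- for each $i\in I$, both $x_i$ and $z_i$ are constant on $R$;
- $\Pr_{x\in X}[x_J=a]\le m^{-0.9|J|}$ for every $J\subseteq P\setminus I$ and every $a\in[m]^J$.

The set $I$ consists exactly of the pigeons whose pointer is constant on $R$. We call them *pinned*, and we call their holes the *labels* of $R$. A cell contained in $R$ inherits these labels.

The *deficiency* and the *weight* of $R$ are
$$\operatorname{def}(R)=\log\frac1{\mu(R)}-(0.9\log m+k)|I|,\qquad \operatorname{wt}(R)=\mu(R)\,2^{\operatorname{def}(R)/2}.$$
Since $\mu(R)\le(m2^k)^{-|I|}$ and $k\le0.1\log m$, we have
$$|I|\le\frac{10\operatorname{def}(R)}{\log m},\qquad \mu(R)\ge2^{-11\operatorname{def}(R)}.\tag{1}$$

The whole space $\Omega_P$ is a cell of deficiency 0. A product of cells over disjoint sets of pigeons is a cell. In such a product, deficiencies add and weights multiply. The weight of a family of disjoint cells is the sum of their weights.

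**Lemma 7.** *A partition of a cell $R$ into at most $\rho$ rectangles can be refined to a partition into cells of total weight at most $2\sqrt\rho\,\operatorname{wt}(R)$.*

*Proof.* Let $I$ be the pinned set of $R$, and let $X\times Y$ be one of the rectangles. Start with $X'=X$ and repeat the following while $X'$ is nonempty.

Choose a maximal set $J\subseteq P\setminus I$, possibly empty, for which some $a$ satisfies $\Pr_{x\in X'}[x_J=a]\ge m^{-0.9|J|}$. Let $X''=\{x\in X':x_J=a\}$. Split $Y$ into at most $2^{k|J|}$ parts $Y''$ according to the entries $(y_i(a_i))_{i\in J}$. Output the rectangles $X''\times Y''$, and remove $X''$ from $X'$.

By the maximality of $J$, each output $R''=X''\times Y''$ is a cell with pinned set $I\cup J$. Since $|X''|\ge m^{-0.9|J|}|X'|$,
$$2^{\operatorname{def}(R'')-\operatorname{def}(R)}\le\frac{\mu(R)}{\mu(X\times Y)}\cdot\frac{|X|}{|X'|}\cdot\frac{|Y|}{2^{k|J|}|Y''|}.$$

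Take square roots and average over a uniform point of $R$, starting with the last factor. By Cauchy–Schwarz, the last factor contributes at most 1. The middle factor contributes
$$\sum\frac{|X''|}{|X|}\Big(\frac{|X'|}{|X|}\Big)^{-1/2}\le\int_0^1v^{-1/2}\,dv=2.$$
By Cauchy–Schwarz again, the first factor contributes at most $\sqrt\rho$. ∎

A *character* is a product $\chi(z)=\prod_{i\in J}\chi_i(z_i)$ of nonconstant $\pm1$-valued parity functions on $Z$. Its *degree* is $|J|$. There are at most $Q^j$ characters of degree at most $j$.

**Lemma 8.** *Let $R$ be a cell with $\operatorname{def}(R)\le\kappa$. Every character $\chi$ of degree $j\ge1$ on its unpinned pigeons satisfies $|\mathbb E_R\,\chi|\le Q^{-8j}$. Consequently, every choice of values for the unpinned pigeons occurs at some point of $R$.*

*Proof.* Write $R=X\times Y$, and let $J$ be the set of pigeons in $\chi$. Define
$$f(y)=\mathbb E_{x\in X}\,\chi(z)=\sum_{a\in[m]^J}\Pr_{x\in X}[x_J=a]\prod_{i\in J}\chi_i(y_i(a_i)).$$
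For uniform $y$, this is a multilinear polynomial of degree $j$ in independent uniform signs, and $\|f\|_2^2\le m^{-0.9j}$.

By (1), the set $Y$ has density at least $2^{-11\kappa}$. Hölder's inequality with $p=11\kappa$ and hypercontractivity give
$$|\mathbb E_{y\in Y}f|\le2\|f\|_p\le2(11\kappa)^{j/2}m^{-0.45j}\le Q^{-8j}.$$
The last assertion follows by Fourier inversion, because $\sum_{j\ge1}Q^jQ^{-8j}<1$. ∎

### 3.2 The signed measure

Let $H$ be a set of main holes. A choice of values for some pigeons is *$H$-legal* if it puts them in distinct main holes outside $H$. A cell is $H$-legal if the values of its pinned pigeons are.

**Lemma 9.** *For every $P$ and every $H$ with $|H|\le c^{12}$, there is a signed measure $\nu$ on $\Omega_P$ such that $|\nu(E)|\le2^{\kappa/9}\mu(E)$ for every set $E$, and every cell $R$ with $\operatorname{def}(R)\le\kappa$ satisfies*
$$|\nu(R)-\mu(R)|\le\varepsilon\mu(R)\ \text{ if $R$ is $H$-legal},\qquad|\nu(R)|\le2^{-\kappa/5}\mu(R)\ \text{ otherwise}.$$

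*Proof.* Let $D=\lceil\kappa/(10\log Q)\rceil$. For a set $J$ of at most $D$ pigeons, let $\pi_J$ be the uniform distribution on their $H$-legal values. All main holes have the same number of values, so these distributions have consistent marginals. We denote them all by $\pi$. Define
$$\lambda=\sum_{\deg\chi\le D}\mathbb E_\pi[\chi]\,\chi,\qquad\nu(E)=\sum_{\omega\in E}\lambda(z(\omega))\,\mu(\omega).$$
Then $|\lambda|\le Q^D\le2^{\kappa/9}$. By orthonormality, $\mathbb E_z[\lambda f]=\mathbb E_\pi[f]$ for uniform $z$ and every function $f$ of at most $D$ of the values.

Let $R$ have $w$ pinned pigeons, with values $\alpha$. By (1), $w\le D/2$. Expand $\lambda(\alpha,\cdot)=\sum_\chi a_\chi\chi$ in the characters of the unpinned pigeons. Then
$$\frac{\nu(R)}{\mu(R)}=\sum_\chi a_\chi\,\mathbb E_R\,\chi,\qquad a_\chi=2^{kw}\,\mathbb E_z[\lambda\mathbf 1_\alpha\chi].$$

The constant coefficient is $a_1=2^{kw}\pi(\alpha)$. If $\deg\chi\le D-w$, then $a_\chi=2^{kw}\mathbb E_\pi[\mathbf 1_\alpha\chi]$, so $|a_\chi|\le a_1$. For every other $\chi$, we have $|a_\chi|\le Q^D$. Lemma 8 now gives
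$$\Big|\frac{\nu(R)}{\mu(R)}-a_1\Big|\le a_1\sum_{j\ge1}Q^{-7j}+Q^D\sum_{j>D/2}Q^{-7j}\le2Q^{-7}a_1+2^{-\kappa/5}.$$

If $\alpha$ is not legal, then $a_1=0$. If it is legal, then
$$a_1=\prod_{j=0}^{w-1}\frac{h^2}{(h-1)(h-|H|-j)}=1+O\Big(\frac{w(|H|+w)}h\Big)=1+O(c^{-10}).\qquad∎$$

Call a family of disjoint cells *tame* if its weight is at most $2^{\kappa/8}$. Subfamilies of a tame family are tame. For fixed $H$, call a cell *good* if it is $H$-legal and has deficiency at most $\kappa$.

**Lemma 10.** *Let $P$, $H$ and $\nu$ be as in Lemma 9. Let $E$ be the union of a tame family, and let $E^\circ$ be the union of its good cells.*

1. *We have $|\nu(E)-\mu(E^\circ)|\le\varepsilon\mu(E^\circ)+\tau$. In particular, $\nu(E)\ge-\tau$.*
2. *Suppose that $E$ is itself an $H$-legal cell of deficiency at most $\kappa/200$. Then the $H$-legal members of the family with deficiency at most $\kappa/2$ cover at least a $1-3\varepsilon$ fraction of $E$.*

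*Proof.* The members with deficiency above $\kappa$ have total measure at most $2^{\kappa/8-\kappa/2}$. They therefore contribute at most $2^{-\kappa/5}$ to $\nu(E)$ in absolute value. Applying Lemma 9 to the other members proves the first part.

For the second part, Lemma 9 and the first part give
$$(1-\varepsilon)\mu(E)\le\nu(E)\le(1+\varepsilon)\mu(E^\circ)+\tau.$$
The members with deficiency above $\kappa/2$ have total measure at most $2^{\kappa/8-\kappa/4}=\tau$. Finally, $2\tau\le\varepsilon\mu(E)$ by (1). ∎

## 4 The blue cost of an interval

From now on, assume that a run exists. Put
$$K=c+1,\qquad\eta=2^{-c^{3.5}},\qquad\delta=2^{-c^4}.$$
Divide the pigeons into $c^7$ *groups* of equal size. We will play $K$ rounds against the run. Each round narrows both the set of assignments and the time interval under consideration.

**Definition 11 (Position).** A *position of level $\ell$*, for $1\le\ell\le K+1$, consists of the following.

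1. A set $L$ of *live* groups, omitting at most $\ell(c^{5.5}+1)$ groups. The other pigeons are *frozen*, and an assignment $\xi$ fixes their pointers and tables.
2. A set $H$ of at most $\ell\kappa$ main holes. Under $\xi$, the frozen pigeons sit in distinct holes, each of which is spare or belongs to $H$.
3. An $H$-legal cell $B=\prod_{g\in L}B_g$, where $B_g$ is a cell over the group $g$ with $\operatorname{def}(B_g)\le8c\ell$.
4. Times $t_0<t_1$ such that all of $B\times\{\xi\}$ is blue at time $t_0$ and red at time $t_1$.

There is a position of level 1: take all groups live, $H=\emptyset$, $B=\Omega$, $t_0=0$ and $t_1=T$.

Within a position, we regard $S_t$ as a set of assignments to the live pigeons, completed by $\xi$. We let $\nu$ be the measure of Lemma 9 for these pigeons and $H$. Note that $\operatorname{def}(B)=O(c^9)$, so
$$\mu(B)\ge2^{-O(c^9)}\quad\text{and}\quad\tau\le\delta^2\mu(B).\tag{2}$$

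The *blue cost* from time $u$ to time $t$ is
$$\operatorname{cost}(u,t)=\nu\big(B\cap(S_u\setminus S_t)\big).$$
It counts the blue points that have been lost, and ignores the red points that have become blue.

**Lemma 12.** *In every position, for all $u$ and all $t<T$,*
$$\operatorname{cost}(u,t+1)\le\operatorname{cost}(u,t)+2\tau,\qquad\nu(B\cap S_{t+1})\ge\nu(B\cap S_t)-2\tau.$$

*Proof.* Cut $B$ into at most $2^{6c}$ rectangles according to the $x$-parts and $y$-parts of $\varphi_u,\varphi_t,\varphi_{t+1}$ on the live pigeons. Lemma 7 refines them to a tame family. Each cell of this family has a single color at each of the three times.

Consider a cell inside $S_t\setminus S_{t+1}$. All its points falsify the same collision clause. The two pigeons of this clause cannot both be frozen. Each of them that is live has a constant pointer on the cell, and so is pinned. Thus either two pinned pigeons share a hole, or a pinned pigeon sits in the hole of a frozen one. In both cases the cell is not $H$-legal.

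By Lemma 10, any union of cells that turn red in this step has $\nu$-measure at most $\tau$. Any union of cells that turn blue has $\nu$-measure at least $-\tau$. Both inequalities follow. ∎

The next lemma turns the one-sided cost into control over both colors.

**Lemma 13.** *In every position there are times $t_0\le u<v\le t_1$ such that:*

1. $\mu(B)/2\le\nu(B\cap S_u)\le\mu(B)/2+2\tau$;
2. $\operatorname{cost}(u,v)\ge\delta\mu(B)$;
3. $\nu\big(B\cap(S_u\triangle S_t)\big)\le3\delta\mu(B)$ *for every $t\in[u,v]$.*

*Proof.* Let $u$ be the last time in $[t_0,t_1]$ with $\nu(B\cap S_u)\ge\mu(B)/2$. Such a time exists by Lemma 9, and $u<t_1$. The first claim follows from Lemma 12.

Let $v>u$ be the first time with $\operatorname{cost}(u,v)\ge\delta\mu(B)$. We have $v\le t_1$, because all of $B$ is red at time $t_1$.

Now let $t\in[u,v]$. Lemma 12 gives $\operatorname{cost}(u,t)\le\delta\mu(B)+2\tau$. The choice of $u$ gives $\nu(B\cap S_t)\le\nu(B\cap S_u)$, and hence
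$$\nu\big(B\cap(S_t\setminus S_u)\big)\le\operatorname{cost}(u,t).$$
Adding the two bounds and using (2) proves the third claim. ∎

## 5 The space lower bound

### 5.1 One round

Take a position of level $\ell\le K$, and let $u,v$ be given by Lemma 13. We construct a position of level $\ell+1$. Along the way we record a group in which a change of cell changes the color at time $u$.

**Step 1: a product space.** For each live group $g$, cut $B_g$ according to the $x$-parts and $y$-parts of $\varphi_u$ and $\varphi_v$ on $g$. Lemma 7 gives a partition $\mathcal P_g$ of $B_g$ into cells, of weight at most $2^{2c+1}\operatorname{wt}(B_g)$.

Call a cell of $\mathcal P_g$ *light* if its deficiency is at most $\operatorname{def}(B_g)+8c$. By Markov's inequality, the other cells cover at most a $2^{1-2c}$ fraction of $B_g$.

A uniform point of $B$ selects a *tuple* in $\prod_{g\in L}\mathcal P_g$, with independent coordinates. We identify a tuple with the product of its cells. Each tuple has a single color at time $u$ and a single color at time $v$. The tuples form a tame family, since their total weight is $2^{O(c^9)}$. Lemmas 10 and 13 and (2) give
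$$\Pr[\text{good}]\ge1-3\varepsilon,\qquad\Pr[\text{blue at }u]=\tfrac12\pm O(\varepsilon),$$
$$\Pr[\text{good, blue at $u$ and red at }v]\ge\delta/2.\tag{3}$$

**Step 2: a blue cell and a red cell.** Draw two independent tuples, and change the first into the second one coordinate at a time. With probability at least $1/5$, the first is blue and the second is red at time $u$. Hence there is a group $i\in L$ such that resampling coordinate $i$ of a random tuple changes blue to red with probability at least $1/(5c^7)$.

Discard the outcomes in which one of these two tuples is not good or has a cell that is not light. This loses at most $6\varepsilon+(c^7+1)2^{1-2c}\le1/(10c^7)$ in probability.

By averaging, there are light cells $A^0,A^1\in\mathcal P_i$ and a set $E$ of tuples over $L\setminus\{i\}$, with $\Pr[E]\ge1/(10c^7)$, such that every $q\in E$ satisfies the following:

- all cells of $q$ are light;
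- both $A^0\times q$ and $A^1\times q$ are good;
- at time $u$, the cell $A^0\times q$ is red and the cell $A^1\times q$ is blue.

**Step 3: robust tuples.** Later rounds will restrict some groups and occupy some holes. We need enough of $E$ to survive this.

For $F\subseteq L\setminus\{i\}$ and a set $\beta$ of main holes, let $E(F,\beta)$ consist of the tuples in $E$ whose cells outside $F$ have no label in $\beta$. Call $q\in E$ *robust* if, whenever $|F|\le K$, $|\beta|\le c^3$ and $q\in E(F,\beta)$, we have
$$\Pr\big[E(F,\beta)\ \big|\ \text{the coordinates in $F$ equal }q_F\big]\ge\eta.\tag{4}$$

For a fixed pair $(F,\beta)$, the tuples in $E(F,\beta)$ that violate (4) have total probability at most $\eta$. There are $2^{O(c^3\log c)}$ pairs. The robust tuples therefore have probability at least $1/(20c^7)$.

**Step 4: the next position.** Apply the concentration inequality to the robust tuples and to the projection onto $L\setminus\{i\}$ of the event in (3). We obtain a robust tuple $q$ and a good tuple $p$, blue at $u$ and red at $v$, that differ in at most $c^{5.5}$ groups of $L\setminus\{i\}$. Set
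$$L'=\{g\in L\setminus\{i\}:p_g=q_g\},\qquad B'_g=p_g=q_g\quad(g\in L').$$

Freeze the groups in $L\setminus L'$ at a point of $\prod_{g\in L\setminus L'}p_g$ that puts all unpinned pigeons in distinct, previously unused spare holes. Such a point exists by Lemma 8. There are enough spare holes, since only $O(c^{6.5})$ of the $c^7$ groups are ever frozen, and these contain fewer than $h$ pigeons.

Obtain $H'$ by adding to $H$:

- the labels of $p_g$ for all $g\in L\setminus L'$;
- the labels of $q_g$ for all $g\in L\setminus(L'\cup\{i\})$;
- the labels of $A^0$ and $A^1$.

The new time interval is $[u,v]$.

**Lemma 14.** *This is a position of level $\ell+1$.*

*Proof.* At most $c^{5.5}+1$ groups were frozen. By (1), at most $40\kappa/\log m\le\kappa$ holes were added to $H$.

Since $p$ is $H$-legal, its newly frozen pinned pigeons sit in distinct main holes outside $H$. These holes belong to $H'$, so condition 2 holds.

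Each $B'_g$ is light, which gives the deficiency bound. The cell $B'$ is a factor of each of the $H$-legal cells $p$, $A^0\times q$ and $A^1\times q$. Every hole added to $H$ is a label of one of these cells in a group outside $L'$. Hence $B'$ is $H'$-legal.

Finally, condition 4 holds because $p$ is blue at time $u$ and red at time $v$. ∎

### 5.2 Counting the values of one sketch

Play rounds $1,\dots,K$. We index the objects of round $\ell$ by $\ell$. Thus the round starts from $L_\ell,\xi_\ell,H_\ell,B^\ell$, and it produces
$$u_\ell,\quad v_\ell,\quad\mathcal P^\ell_g,\quad i_\ell,\quad A^0_\ell,\quad A^1_\ell,\quad E_\ell,\quad q^\ell.$$
The last position has index $K+1$.

The groups $i_1,\dots,i_K$ are distinct. The intervals are nested, so the time $t=u_K$ lies in every $[u_\ell,v_\ell]$. For $j>\ell$ and $e\in\{0,1\}$, we have
$$A^e_j\subseteq B^{\ell+1}_{i_j}=q^\ell_{i_j}.\tag{5}$$

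We now make $\varphi_t$ constant on cells. For each group $g$, start with the one-cell partition $\{B^1_g\}$. In each round $\ell$ in which $g$ is live, replace the cell $B^\ell_g$ by its partition $\mathcal P^\ell_g$. At the end, cut every cell according to the $x$-part and $y$-part of $\varphi_t$ on $g$, and apply Lemma 7. Call the resulting cells *leaves*.

The leaves of one group have total weight at most $2^{(2c+1)(K+1)}$. Therefore the tuples of leaves over any set of groups form a tame family.

Choose, one after another, a leaf $C^e_j\subseteq A^e_j$ for each $j\in[K]$ and $e\in\{0,1\}$. We require two properties.

- Its deficiency is at most $\operatorname{def}(A^e_j)+8c$.
- Its newly pinned pigeons sit in distinct main holes outside a set $U$. This set consists of $H_{K+1}$, the labels of $B^{K+1}$, and the labels of the leaves already chosen.

The first property fails on at most a $2^{1-2c}$ fraction of $A^e_j$, by Lemma 7 and Markov's inequality. The second fails on at most a $3\varepsilon$ fraction. To see this, apply Lemma 10(2) to $A^e_j$, with forbidden set $U$ minus the labels of $A^e_j$; here $|U|\le c^{12}$. Thus the choices are possible.

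Each chosen leaf has deficiency $O(c^2)$. By (1), all of them together have $O(c^3/\log m)\le c^3$ labels.

**Lemma 15.** *For each $\ell\in[K]$, there is an assignment $\theta_\ell$ to all groups other than $i_\ell,\dots,i_K$ with the following property. For every $e=(e_\ell,\dots,e_K)\in\{0,1\}^{K-\ell+1}$, the set*
$$C^{e_\ell}_\ell\times\dots\times C^{e_K}_K\times\{\theta_\ell\}$$
*is blue at time $t$ if $e_\ell=1$, and red at time $t$ if $e_\ell=0$.*

*Proof.* Write $C^e=\prod_{j\ge\ell}C^{e_j}_j$, and put
$$F=\{i_{\ell+1},\dots,i_K\},\qquad L^*=L_\ell\setminus(F\cup\{i_\ell\}).$$
Let $\beta$ be the set of all labels of the leaves $C^0_j,C^1_j$ with $j\ge\ell$. Call a label of such a leaf *old* if it is inherited from the corresponding cell $A^0_j$ or $A^1_j$, and *new* otherwise.

*Each $C^e$ is $H_\ell$-legal.* The old labels from round $j$ avoid $H_j$. This set contains $H_\ell$ and the old labels from all earlier rounds. The new labels avoid $H_{K+1}$, which contains all old labels, and they avoid each other.

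*The tuple $q^\ell$ belongs to $E_\ell(F,\beta)$.* Fix $g\in L^*$. By Step 4 and induction on $j$, for every $j$ with $\ell<j\le K+1$ the labels of $q^\ell_g$ satisfy the following:

- if $g\in L_j$, they are labels of $B^j_g$;
- if $g\notin L_j$, they belong to $H_j$.

The case $j=K+1$ shows that the new labels avoid them. For $\ell<j\le K$, the old labels from round $j$ avoid them because $A^0_j\times q^j$ and $A^1_j\times q^j$ are $H_j$-legal and $g\ne i_j$. The old labels from round $\ell$ avoid them because $A^0_\ell\times q^\ell$ and $A^1_\ell\times q^\ell$ are legal. This proves the assertion.

*Many completions have the required colors at time $u_\ell$.* Let $B^*=\prod_{g\in L^*}B^\ell_g$. Consider the tuples $r\in\prod_{g\in L^*}\mathcal P^\ell_g$ for which $(q^\ell_F,r)\in E_\ell(F,\beta)$. Since $q^\ell$ is robust, they cover at least an $\eta$ fraction of $B^*$.

Each such $r$ is $(H_\ell\cup\beta)$-legal and has deficiency $O(c^9)$. By Lemma 10(2), at least half of $r$ is covered by $(H_\ell\cup\beta)$-legal tuples of leaves with deficiency at most $\kappa/2$. Let $\mathcal R$ be the family of all these tuples of leaves. It has total measure at least $\eta\mu(B^*)/2$.

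For every $r^*\in\mathcal R$ and every $e$, the cell $C^e\times r^*$ is $H_\ell$-legal and has deficiency at most $\kappa$. By (5) and Step 2, when completed by $\xi_\ell$ it is blue at time $u_\ell$ if $e_\ell=1$, and red at that time if $e_\ell=0$. It also has a single color at time $t$.

*Some completion keeps all these colors at time $t$.* Suppose instead that for every $r^*\in\mathcal R$ there is an $e$ for which $C^e\times r^*$ has different colors at times $u_\ell$ and $t$.

The set $B^\ell\cap(S_{u_\ell}\triangle S_t)$ is a union of tuples of leaves over $L_\ell$, and so is the union of a tame family. By (1), $\mu(C^e)\ge2^{-O(c^3)}$ for every $e$. The good members of this family therefore have total measure at least
$$2^{-O(c^3)}\eta\,\mu(B^*)\ge2^{-O(c^3)}\eta\,\mu(B^\ell).$$
For the measure $\nu$ of round $\ell$, Lemma 10(1) gives
$$\nu\big(B^\ell\cap(S_{u_\ell}\triangle S_t)\big)\ge2^{-O(c^3)}\eta\,\mu(B^\ell)-\tau>3\delta\mu(B^\ell).$$
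This contradicts Lemma 13(3).

Hence some $r^*\in\mathcal R$ keeps the required color for every $e$. Let $\theta_\ell$ consist of any point of this $r^*$, together with $\xi_\ell$. ∎

*Proof of Theorem 6.* For $j\in[K]$ and $b\in\{0,1\}$, let $\sigma^b_j$ be the contribution of the group $i_j$ to $\varphi_t$ on the leaf $C^b_j$. This contribution is constant on the leaf. We claim that the $2^K$ sums
$$\sigma^{e_1}_1+\dots+\sigma^{e_K}_K,\qquad e\in\{0,1\}^K,$$
are distinct.

Suppose that $e\ne e'$ give the same sum, and let $\ell$ be the first index at which they differ. Cancelling the common terms gives
$$\sum_{j\ge\ell}\sigma_j^{e_j}=\sum_{j\ge\ell}\sigma_j^{e'_j}.$$
Thus $\varphi_t$ takes the same value on $\prod_{j\ge\ell}C^{e_j}_j\times\{\theta_\ell\}$ and on $\prod_{j\ge\ell}C^{e'_j}_j\times\{\theta_\ell\}$. By Lemma 15, one of these sets is blue at time $t$ and the other is red. This is impossible, since $S_t$ is a union of fibers of $\varphi_t$.

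The claim shows that a partial sum of $\varphi_t$ takes at least $2^K>2^c$ values. This contradicts the definition of a sketch. ∎

## 6 Conclusions and open problems

We have shown that Cutting Planes with polynomially bounded coefficients needs space $N^{\Omega(1)}$ on explicit 4-CNF formulas, while unbounded coefficients allow space 5. The argument never uses that the lines are inequalities. It applies to any sound system in which a configuration is a Boolean function of a few linear forms with small coefficients.

Our exponent $\gamma$ is very small, and we have not tried to optimize it. It remains open whether $\mathrm{CP}^*$ needs nearly linear space on some formula of bounded width. Our proof also relies on the lifted structure of $\Phi_c$, and it does not cover Tseitin formulas or random formulas. Finally, it would be interesting to know whether the blue pebbling cost of a graph gives a lower bound on the $\mathrm{CP}^*$ space of a suitable lifting of its pebbling formula.

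## References

[Bei94] R. Beigel. Perceptrons, PP, and the polynomial hierarchy. *Computational Complexity* 4, 1994.

[BN21] S. Buss and J. Nordström. Proof complexity and SAT solving. In *Handbook of Satisfiability*, 2nd edition, 2021.

[CLRS16] S. O. Chan, J. R. Lee, P. Raghavendra and D. Steurer. Approximate constraint satisfaction requires large LP relaxations. *Journal of the ACM* 63, 2016.

[GLM+16] M. Göös, S. Lovett, R. Meka, T. Watson and D. Zuckerman. Rectangles are nonnegative juntas. *SIAM Journal on Computing* 45, 2016.

[GP18] M. Göös and T. Pitassi. Communication lower bounds via critical block sensitivity. *SIAM Journal on Computing* 47, 2018.

[GPT15] N. Galesi, P. Pudlák and N. Thapen. The space complexity of cutting planes refutations. *CCC*, 2015.

[GPW17] M. Göös, T. Pitassi and T. Watson. Query-to-communication lifting for BPP. *FOCS*, 2017.

[HN12] T. Huynh and J. Nordström. On the virtue of succinct proofs: amplifying communication complexity hardness to time-space trade-offs in proof complexity. *STOC*, 2012.

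[JT26] L.-M. Jaser and J. Torán. The blue pebbling cost and the space in tree-like and negative Resolution. arXiv:2608.06443, 2026.

[KMR17] P. Kothari, R. Meka and P. Raghavendra. Approximating rectangles by juntas and weakly-exponential lower bounds for LP relaxations of CSPs. *STOC*, 2017.

[Mar96] K. Marton. Bounding $\bar d$-distance by informational divergence: a method to prove measure concentration. *Annals of Probability* 24, 1996.

[OD14] R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.

[REGR26] S. F. de Rezende, D. Engström, Y. Ghannane and K. Risse. Superpolynomial length lower bounds for tree-like semantic proof systems with bounded line size. arXiv:2604.28172, 2026.

[RMN+20] S. F. de Rezende, O. Meir, J. Nordström, T. Pitassi, R. Robere and M. Vinyals. Lifting with simple gadgets and applications to circuit and proof complexity. *FOCS*, 2020.

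[RNV16] S. F. de Rezende, J. Nordström and M. Vinyals. How limited interaction hinders real communication (and what it means for proof and circuit complexity). *FOCS*, 2016.

[RPR23] S. F. de Rezende, A. Potechin and K. Risse. Clique is hard on average for unary Sherali–Adams. *FOCS*, 2023.
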